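# Shortest Common Superstring Below Factor Two, With or Without Reverse Complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 1.99-approximation for Shortest Common Superstring. The same ratio holds for the variant with reverse complements. The best previous ratios were 2 and 22/9 + ε, respectively.

## 1. Introduction

Given a finite set $S$ of strings, the Shortest Common Superstring problem (SCS) asks for a shortest word containing each $s\in S$ as a factor, that is, as a contiguous substring. In the variant with reverse complements (SCS-RC), the alphabet has an involution $c\mapsto\bar c$. The reverse complement of $w=c_1\cdots c_k$ is $\bar w=\bar c_k\cdots\bar c_1$, and a solution must contain $s$ or $\bar s$ for each $s\in S$.

**Previous results.** For SCS, Blum, Jiang, Li, Tromp and Yannakakis [1] gave a 3-approximation. Later ratios include $5/2$ by Sweedyk [12], $2\frac{11}{23}$ by Mucha [10], $2.466$ by Englert, Matsakis and Veselý [4], and $7/3$ by Chukhin, Kulikov, Mihajlin and Smal [3]. Factor 2 had been the target since the 1988 greedy conjecture of Tarhio and Ukkonen [13], which was recently refuted [2]. A September 2026 preprint of OpenAI [11] attains factor 2 by a different algorithm.

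The study of SCS-RC goes back to Jiang, Li and Du [9]. The best known ratio is $22/9+\varepsilon$, due to Yamano and Shibuya [14].

We show that factor 2 can be beaten for both problems.

**Theorem 1.** *SCS and SCS-RC have deterministic polynomial-time $1.99$-approximation algorithms, over arbitrary alphabets.*

We have not optimized the constant, and the polynomial has very large degree.

It suffices to treat SCS-RC. Given an SCS instance, let the complements be new letters. Any SCS-RC solution then becomes an ordinary superstring when its maximal blocks of new letters are reverse complemented.

**Outline.** Let $W$ be the weight of the greedy cycle cover, and let $E=\mathrm{OPT}-W$.

Sections 3–5 construct a solution of length at most $2W+\frac53E$. The algorithm connects the cycles using a matching forest. The analysis decomposes the difference between the cover and an optimal solution. This already beats factor 2 unless $E$ is small.

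Section 6 cuts an optimal solution into pieces of constant description size, finds a fractional family of such pieces by linear programming, and samples from it. A cycle contained in a sampled piece can be deleted. Deletion may harm cycles that would have been connected through it, and the cycle-cover inequality of [3, 14] bounds this harm.

**Borrowed ideas.** We use the hierarchical graph of [7, 8]. From [11] we take the idea of giving each cycle one extra period to pay for a link to another cycle, and of breaking circular links with the target's budget. We do not use the forced occurrence counts of [11] or its theorem. The shortcut in Section 4 is a form of the classical overlap exchange inequality [13].

## 2. Preliminaries

Write $t^+=\max(t,0)$, and let $\epsilon$ be the empty word. We may assume that $S$ is nonempty, that $\epsilon\notin S$, and that no member of $S$ is a factor of another member or of its reverse complement. Input strings may be used in either orientation.

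### The greedy cycle cover

Each input string has two *ends*, and reverse complementation exchanges left and right. Given distinct ends $\alpha,\beta$, possibly of the same string, orient their strings as $u,v$ so that $\alpha$ is the right end of $u$ and $\beta$ is the left end of $v$. Their *overlap* is the longest word that is a proper suffix of $u$ and a proper prefix of $v$. Exchanging $\alpha$ and $\beta$ replaces $(u,v)$ by $(\bar v,\bar u)$, so the overlap length is symmetric.

Repeatedly match two unmatched ends with longest overlap. Call the matched pairs *joints*. For a joint $e$ with a chosen direction, write $u_e,v_e$ for its strings and $x_e$ for their overlap. The *length* of $e$ is $|x_e|$. The greedy rule gives:

**(G)** The overlap of two distinct ends is no longer than the longer of the joints containing them.

Following strings and joints alternately partitions $S$ into *cycles*. This is the cover computed by MGREEDY-RC [9, 14].

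Lay out the strings of a cycle $A$ repeatedly, overlapping them at the joints. This gives a bi-infinite *text* of period $p_A$, where $p_A$ is the total length of the strings of $A$ minus the total length of its joints. A *word of $A$* is a factor of this text or of its reverse complement. Let $\ell_A$ be the length of a shortest joint of $A$. Put
$$p(X)=\sum_{A\in X}p_A,\qquad W=\sum_Ap_A,\qquad E=\mathrm{OPT}-W.$$

We use three known facts.

**(F1)** $W\le\mathrm{OPT}$ [1, 9].

**(F2)** A common word of distinct cycles $A,D$ has length less than $p_A+p_D$.

This follows from the Fine–Wilf theorem [5], since the period words are primitive and pairwise inequivalent under rotation and reverse complementation [1, 9]; see [14, Section 2.3].

**(F3)** $\sum_A(\ell_A-p_A)^+\le\mathrm{OPT}$.

Yamano and Shibuya [14, Section 3] prove the slightly stronger bound $\sum_{A:\,\ell_A>p_A}(\ell_A-p_A+2)\le\mathrm{OPT}$. For ordinary SCS it is due to Chukhin et al. [3, Section 3.1].

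### Tours

A *step* either appends a letter to a word, at cost 1, or deletes its first letter, at cost 0. A *tour* is a closed walk of steps. The cheapest walk from $u$ to $v$ costs $|v|$ minus the length of the longest suffix of $u$ that is a prefix of $v$.

A list of intervals $[l_i,r_i)$ in one word is *ordered* if both endpoint sequences are nondecreasing. We identify an interval with the word it spells. An ordered list can be traversed at cost $r_{\rm last}-r_{\rm first}$. It also lies on a tour through $\epsilon$ of cost $r_{\rm last}-l_{\rm first}$.

Reversing a tour and reverse complementing its words gives a tour of the same cost. We therefore say that a tour *visits* $w$ if it passes through $w$ or $\bar w$. Two tours are *adjacent* if they visit a common word. Adjacent tours can be spliced, after reversing one if necessary.

Consequently, a connected family of tours that visits $\epsilon$ and every input string yields a solution whose length is its total cost. To obtain it, splice the tours and read the appended letters, starting at $\epsilon$.

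Each cycle $A$ has its *own tour*, of cost $p_A$. At each joint $e$, this tour goes from $u_e$ through its suffixes down to $x_e$, and then through the prefixes of $v_e$. The words it visits, in both orientations, are the *windows* of $A$. Every window is a factor of an input string of $A$, and the shortest has length $\ell_A$.

We add a formal *root* $0$, with $p_0=0$, whose only word and only window is $\epsilon$. Its own tour is trivial. Fact (F2) also holds between a cycle and the root.

## 3. The connection algorithm

A *state* labels each cycle *loose*, *grounded* or *deleted*. The root is always grounded. A *completion* is a family of tours that, together with the own tours of the non-deleted cycles, connects every loose cycle to a grounded cycle or the root.

**Theorem 2.** *For each instance and greedy cover there is a map $s$ from cycles to cycles or the root, independent of the state, with the following property. Given a state with loose set $L$, a polynomial-time algorithm finds a completion of cost at most*
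$$p(L)+2E+\sum_{A\in L:\ s(A)\text{ deleted}}(\ell_A-p_A)^+. \tag{a}$$
*If no cycle is deleted, the cost is at most*
$$p(L)+\tfrac53E. \tag{b}$$

The map $s$ is used only in the analysis. When all cycles are loose, (b) gives a solution of length at most $2W+\frac53E$.

A *connector* $(X,y)$ consists of a set $X$ of one to five loose cycles and a window $y$ of a specified *host* $D\notin X$. The host is a non-deleted cycle or the root. In the latter case the connector is *rooted*.

Let $c(X,y)$ be the least cost of a tour visiting $y$ and a window of each cycle in $X$. Let $c_0(X,y)$ be the least cost of such a tour that also visits $\epsilon$. The connector's *price* is
$$\pi(X,y)=\max\{c(X,y),\ c_0(X,y)-p_D\}.$$
These quantities can be computed in polynomial time by enumerating the windows, their orientations and their cyclic order.

**Phase 1.** While some connector has $\pi(X,y)\le p(X)$, do the following.

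- If its host $D$ is grounded, buy the tour of cost $c(X,y)$ and ground $X$.
- Otherwise, buy the tour of cost $c_0(X,y)$ and ground $X\cup\{D\}$.

Each purchase costs at most the total period of the newly grounded cycles. After this phase,
$$\pi(X,y)>p(X)\quad\text{for every connector.} \tag{1}$$

**Phase 2.** A *plan* partitions the remaining loose cycles into *units* of two kinds.

- A *link* consists of one cycle $A$ and a window $y$ of a non-deleted host $D\ne A$, possibly the root. Its price is $\max\{p_A,c(\{A\},y)\}$.
- A connector $(X,y)$ with $|X|\le2$ is a unit of price $\pi(X,y)$. If $|X|=2$ and the host $D$ is not the root, we require $\ell_D<\ell_A$ for both $A\in X$.

The links, directed toward their hosts, must form an acyclic graph. Phase 2 finds a cheapest plan and converts it into a completion.

**Lemma 3.** *A cheapest plan can be found in polynomial time. Any plan can be converted in polynomial time into a completion costing at most its total price.*

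*Proof.* In a mixed graph, regard both ends of an undirected edge as heads. A *matching forest* is a set of edges and arcs that forms an undirected forest and in which each vertex is a head at most once. Giles [6] showed that a maximum-weight matching forest can be found in polynomial time.

Take the loose cycles as vertices, and represent the possible units as follows:

- a link from $A$ to a loose host $D$ is an arc with tail $D$ and head $A$;
- a two-element unit is an undirected edge;
- any other unit is an undirected edge to a private dummy vertex.

Give a unit on $X$ the weight $M|X|$ minus its price, where $M$ exceeds the sum of all prices. Plans correspond to matching forests in which every loose cycle is a head. A plan exists, since every cycle can link to the root. Hence a maximum-weight matching forest is a cheapest plan.

Given a plan, buy the tour of cost $c$ for each unit. Direct each unit with a loose host to the unit containing that host. The only obstacles to a completion are the directed cycles of this graph, and these are pairwise disjoint.

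Each such directed cycle contains a connector whose host forms a one-element unit. Indeed, if it has no two-element unit, any connector on it will do, and one exists because links are acyclic. It cannot consist entirely of two-element units, because $\min_{A\in X}\ell_A$ would strictly decrease around it. In the remaining case, some two-element unit is followed by a one-element unit.

Take such a connector $(X,y)$, with host $D$. Replace its tour and the tour of $D$'s unit by one tour of cost $c_0(X,y)\le\pi(X,y)+p_D$. The price of $D$'s unit is at least $p_D$, by definition or by (1), so the two prices pay for the replacement. Now $X$ and $D$ are connected to $\epsilon$, and so is every unit leading to them. ∎

It remains to show that a cheap plan exists.

## 4. Decomposing an optimal solution

Fix an optimal solution $T$ and one occurrence in $T$ of each input string, in some orientation. These occurrences cover $T$, and none contains another. Thus they form an ordered list.

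### Circuits

The *color* of a joint is its cycle. Add a dummy joint, colored by the root, with $u=v=x=\epsilon$.

A *circuit* is a cyclic sequence of distinct joints, each given a direction, with a word called a *seam* between each joint $e$ and its successor $f$. The seam is a suffix of $u_e$ and a prefix of $v_f$, and is proper in both unless it is empty. The *value* of a circuit is the total length of its joints minus the total length of its seams. A circuit may be reversed, reverse complementing all its words.

By (G), **every seam is no longer than the longer of its two joints.**

Call a joint $e$ *free* if both adjacent seams have length at most $|x_e|$. They are then a prefix $y$ and a suffix $y'$ of $x_e$. If the circuit has another joint, we can *shortcut* $e$ by removing it and replacing $y,y'$ by their intersection inside $x_e$. The new seam has length $(|y|+|y'|-|x_e|)^+$. It is a suffix of $y$ and a prefix of $y'$, and the value does not increase.

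A longest joint is always free, and a one-joint circuit has nonnegative value. Hence **every circuit has nonnegative value.**

Pair the facing ends of consecutive occurrences in $T$, using their intersections as seams. Pair the two outer ends with the two sides of the dummy joint. Alternating between this pairing and the joints partitions all joints into circuits. Writing $\|S\|=\sum_{w\in S}|w|$, their total value is
$$(\|S\|-W)-(\|S\|-\mathrm{OPT})=E.$$

Discard the circuits with only one color. Each cycle $A$ still has a joint, because its first string in $T$ follows a string of another cycle or the dummy. Let $m_A$ be the length of a shortest remaining joint of $A$. These numbers are fixed from now on.

### Blocks

A *block* has a *value* $\rho\ge0$, *owns* some cycles, and is of one of four kinds. We abbreviate $p_{A_i}$ to $p_i$.

**Singleton.** It owns one cycle $A$, and $\ell_A-p_A\le\rho$.

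**Ring.** It has distinct members $A_1,\dots,A_k$, with $k\ge2$ and windows $x_1,\dots,x_k$. One member may be the root. Some word contains $x_1,\dots,x_k,x_1,\dots,x_k$ as an ordered list, with each second copy exactly $\rho$ positions after the first. The ring owns some of its non-root members.

**Chain.** It has a host $D$ and members $A_1,\dots,A_k$, with $k\ge1$. These are distinct cycles, with windows $y,x_1,\dots,x_k$. Some word contains the ordered list
$$y=[0,h),\quad x_1=[l_1,r_1),\ \dots,\ x_k=[l_k,r_k),\qquad l_1=0.$$
There are integers $0=\rho_0\le\rho_1\le\dots\le\rho_k=\rho$ such that:

- **(C1)** $\rho_i-\rho_{i-1}$ is a multiple of $p_i$, and $\rho_1>0$ if $k\ge2$.
- **(C2)** $y$ also occurs at $[\rho_i,\rho_i+h)$, where $l_i\le\rho_i$ and $\rho_i+h\le r_i<\rho_i+h+p_i$.
- **(C3)** The chain owns some of its members, and all of them if $k\ge2$. Every owned member satisfies $m_{A_i}>m_D$.

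**Closed chain.** This is a chain that also owns its host $D$ and satisfies:

- **(C4)** $h\ge p_D$, and $[\rho,r_k)$ is a word of $D$.

**Lemma 4.** *For every set $R$ of cycles, there are blocks of total value at most $E$ such that each cycle in $R$ is owned exactly once and no other cycle is owned.*

*Proof.* For each $A\in R$, *mark* one remaining joint of $A$ of length $m_A$. We process each circuit separately and stop when it has no marked joint. Whenever processing continues, the circuit will have at least two colors.

Call a joint *protected* if the circuit has exactly two colors and this joint is the only one of its color. Apply the first applicable case below.

*Case 1: some free joint is neither marked nor protected.* Shortcut it. At least two colors remain.

In the other cases every free joint is marked or protected. In particular, the free joints have distinct colors.

*Case 2: all joints are free.* Merge their words along the seams, going around twice. This gives a ring whose value is the value of the circuit. Let it own the colors of its marked joints, and stop.

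*Case 3: some joint is not free.* Among all seams adjacent to non-free joints, choose a longest one, $y$. Let $g$ be an adjacent non-free joint, let $D$ be its color, and put $h=|y|$. Then $h>|x_g|$. Reverse the circuit if necessary so that $y$ follows $g$. As a suffix of $u_g$ longer than $x_g$, the word $y$ is a window of $D$.

Let $e_1,e_2,\dots$ be the joints after $g$, with words $x_i$ and colors $A_i$. By (G), $|x_1|\ge h$. Thus $e_1$ is free, since otherwise it would have a seam longer than $h$. Place $x_1$ at $[0,r_1)$, so that $y=[0,h)$, and set $\rho_0=0$.

Suppose that $e_i$ is free and that $x_i=[l_i,r_i)$ contains $y$ at position $\rho_{i-1}$. Shift this occurrence right by multiples of $p_i$, as far as it fits in $x_i$. Its final position $\rho_i$ satisfies (C2). Write the seam after $e_i$ as $[l_{i+1},r_i)$.

- If $\rho_i\le l_{i+1}$, finish with $k=i$ and $\rho=\rho_i$.
- Otherwise this seam contains the shifted $y$ and is longer than $h$. By the choice of $y$, the joint $e_{i+1}$ is free. Place $x_{i+1}$ at $[l_{i+1},r_{i+1})$ and continue.

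The construction finishes before it returns to $g$, because $g$ is not free. If $k\ge2$, then $\rho_1>l_2\ge0$. Hence (C1) holds.

If $e_i$ is marked, then $m_{A_i}=|x_i|\ge h>|x_g|\ge m_D$. If it is protected, it is the only joint of its color. In both cases $A_i\ne D$. When $k\ge2$ the circuit therefore has at least three colors, so all of $e_1,\dots,e_k$ are marked. Create a chain owning the colors of its marked joints. It satisfies (C3).

Remove $e_1,\dots,e_k$. The new seam after $g$ is
$$[\rho,\rho+h)\cap[l_{k+1},r_k).$$
It is a suffix of $y$ and a prefix of the old last seam, so it is a valid seam. The value of the circuit decreases by
$$l_{k+1}-h+(\rho+h-l_{k+1})^+\ \ge\ \rho.$$

If no marked joint remains, stop. If a marked joint and at least two colors remain, continue processing. Otherwise all remaining joints have color $D$, and one is marked. We finish in one of two ways.

*The new seam is shorter than $p_D$.* Repeatedly shortcut a longest joint, keeping the marked joint until last. This is possible because it is a shortest one. The minimum seam length never increases, so the final value exceeds $m_D-p_D\ge\ell_D-p_D$. Create a singleton for $D$ with this value.

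*The new seam has length at least $p_D$.* The word $[\rho,r_k)$ is covered by $y$ and the old last seam. Both are words of $D$, and they overlap in at least $p_D$ letters. Thus $[\rho,r_k)$ has period $p_D$ and begins with a full period of $D$. This proves (C4). Let the chain own $D$ as well, making it closed.

Each block is paid for by a decrease in circuit value or by a final circuit value. Since circuit values are nonnegative, the total is at most $E$. ∎

## 5. From blocks to a plan

Fix the state after Phase 1. The *excess* of a unit on $X$ is its price minus $p(X)$.

**Lemma 5.** *Suppose windows $[l_i,r_i)$ of distinct loose cycles $A_1,\dots,A_n$ form an ordered list in one word. Put*
$$a_i=l_i+p_i,\qquad b_i=r_i-p_i.$$
*Then $b_i<a_j$ whenever $i<j$. Moreover, the cycles can be partitioned into rooted connectors of size at most two, with total excess at most*

- *$b_n-a_1$, if $n$ is even;*
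- *$b_n-a_1+p_j$, if $n$ is odd, for any chosen odd index $j$.*

*Proof.* If $i<j$ and $r_i>l_j$, then $[l_j,r_i)$ is a word of both cycles. So (F2) gives $r_i-l_j<p_i+p_j$ in all cases, which is the first claim.

The rooted pair $\{A_i,A_{i+1}\}$ has price at most $r_{i+1}-l_i$, hence excess at most $b_{i+1}-a_i$. The rooted connector on $A_j$ alone has excess at most $b_j-a_j+p_j$. Pair consecutive cycles, leaving $A_j$ alone when $n$ is odd. Sum these bounds using $b_i<a_{i+1}$. ∎

Call a loose cycle $A$ *easy* if it has a link of price $p_A$ to a non-deleted cycle $D$ with $m_D<m_A$.

Give each owned cycle a *support*:

- in a singleton, the root;
- in a ring, the next member in cyclic order;
- for a member of a chain, closed or not, the host;
- for the host of a closed chain, the first member.

**Lemma 6.** *Consider a block of value $\rho$. Let $I$ consist of the cycles it owns that are loose, are not easy, and have non-deleted support. Then $I$ can be partitioned into units of total excess at most $2\rho$. If $I$ contains every cycle owned by the block, the bound is $\frac53\rho$. Each link used goes to the root, to a cycle with smaller $m$, or to a member of a two-element unit.*

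*Proof.* Assume $I\ne\emptyset$. Call the block *full* if $I$ contains all the cycles it owns. For a singleton, link to the root.

**Rings.** A tour of cost $\rho$ visits all the ring's windows.

Suppose $I=\{A\}$. Let $[l,r)$ be its window and $[l',r')$ the next window, which belongs to its support $D$. Applying (F2) to $[l',r')$ and $[l+\rho,r+\rho)$ gives $r'-l<\rho+p_A+p_D$. So the connector from $A$ to this window has price at most $\rho+p_A$, and excess at most $\rho$.

Otherwise number the members of $I$ as $1,\dots,n$ in ring order. Comparing with the second copy of the first window gives $b_j<a_1+\rho$ for $j\ge2$. If $n$ is even, Lemma 5 gives excess at most $\rho$.

If $n$ is odd, Lemma 5 gives at most $\rho+p_n$. Alternatively, pair $1,\dots,n-1$ and link $n$ to $1$ using the ring's tour. This gives at most $\rho+(\rho-p_n)^+$. The smaller bound is at most $\frac32\rho$.

**Chains: common estimates.** Put $q=p_D$ and $\tau=(h-q)^+$. The word $y$ is a word of the host and of every member. By (F2),
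$$\tau<p_i,\qquad h<p_i+p_j\quad(i\ne j). \tag{2}$$
This holds for all members, whether or not they lie in $I$.

Since $I\ne\emptyset$, the host is not deleted. Renumber the members lying in $I$ as $1,\dots,n$, in order, each keeping its numbers $l_i,r_i,\rho_i$. By (C2),
$$a_i\ge p_i,\qquad \rho_i+h-p_i\le b_i<\rho+h. \tag{3}$$

Each of these members has $\ell_{A_i}>h\ge\ell_D$. To see this, suppose $\ell_{A_i}\le h$. Window lengths change by one along the own tour, and $|x_i|\ge h$, so $A_i$ has a window of length exactly $h$. In the suitably oriented text of $A_i$, this window fits in an ordered list between two copies of $y$ at distance $p_i$. This gives a link of price $p_i$ to $D$. By (C3), $A_i$ would be easy, a contradiction. Thus any two of these members form a permitted unit with host $D$.

Let $X\subseteq\{1,\dots,n\}$ have at most five elements and largest element $j$. Walk from $y=[0,h)$ through the windows of $X$. By (C2), we can continue in the text of $A_j$ to the copy of $y$ at position $\rho_j+p_j$. There is also a tour through $\epsilon$, $y$ and these windows of cost $r_j<\rho_j+h+p_j$. Hence
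$$c(X,y)\le\rho_j+p_j,\qquad \pi(X,y)\le\rho_j+p_j+\tau. \tag{4}$$
In particular, the link from $j$ to $D$ has excess at most $\rho_j$. Combining (4) with (1) gives
$$\rho+\tau>p_1+\dots+p_{j-1}\qquad(1\le j\le\min\{n,5\}). \tag{5}$$

We also need one observation:
$$\text{if the block is full, } n\ge2\text{ and }\rho>p_1,\text{ then }\rho-p_1>\tau. \tag{6}$$
Indeed, in this situation no member was dropped in the renumbering. By (C1), $\rho$ is a sum of member periods in which $p_1$ occurs. Every further summand exceeds $\tau$.

**Chains: partitioning the members.**

*If $n=1$,* link to $D$. The excess is at most $\rho$.

*If $n=2$,* use the connector $(\{1,2\},y)$. By (4), its excess is at most $\rho+\tau-p_1\le\rho$.

*If $n\ge4$ is even,* Lemma 5, (3) and (2) give excess at most
$$\rho+h-p_1\le\rho+\min(p_2,p_3). \tag{7}$$
By (5) with $j=4$, and since $\tau<p_1$, we have $\rho>p_2+p_3$. So the excess is at most $\frac32\rho$.

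*If $n\ge3$ is odd,* link $1$ to $D$ and pair the others. Since $a_2>b_1$, (3) bounds the excess by
$$\rho_1+b_n-b_1\le\rho+p_1. \tag{8}$$

For $n\ge5$, Lemma 5 with $j=3$ gives the alternative bound $\rho+h-p_1+p_3\le\rho+p_2+p_3$. By (5) with $j=5$, we have $\rho>p_1+p_2+p_3$. So one of the two bounds is at most $\frac32\rho$.

For $n=3$, (5) gives $\rho>p_1$, so (8) is at most $2\rho$. If the block is full, consider also the connector $(\{1,2\},y)$ together with the link from $3$ to $D$. By (4) and (6), their excess is at most
$$2\rho+\tau-p_1\le3\rho-2p_1.$$
The better of the two choices has excess at most
$$\tfrac23(\rho+p_1)+\tfrac13(3\rho-2p_1)=\tfrac53\rho.$$

This proves the lemma unless the chain is closed and $D\in I$.

**Closed chains with $D\in I$.** Give $D$ index $0$ and window $y=[0,h)$, so that $a_0=q$. The rooted connector on $D$ alone has excess at most $\tau$.

For every member $j$, the interval $[\rho,r_j)$ is empty or is a word of both $D$ and $A_j$, by (C2) and (C4). Therefore
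$$r_j<\rho+q+p_j,\quad\text{that is,}\quad b_j-a_0<\rho. \tag{9}$$
The rooted connector on $\{0,\dots,j\}$ has price at most $r_j$. So (1) gives
$$\rho>p_1+\dots+p_{j-1}\qquad(1\le j\le\min\{n,4\}). \tag{10}$$

*If $n$ is odd,* apply Lemma 5 to $0,\dots,n$. By (9), the excess is at most $\rho$.

*If $n=2$,* root $D$ alone and use $(\{1,2\},y)$. The excess is at most $\rho+\tau$. By (10), $\rho>p_1>\tau$, so this is at most $2\rho$. If the block is full, (6) gives $\rho>2\tau$, and the excess is at most $\frac32\rho$.

*If $n\ge4$ is even,* root $D$ alone and use (7). The excess is at most $\rho+\tau+\min(p_2,p_3)$. The last two terms total at most the sum of the two smallest of $p_1,p_2,p_3$. By (10), this sum is at most $\frac23\rho$.

*If $n=0$ and $\rho>0$,* then $\rho$ is at least some member's period, so $\tau<\rho$. Root $D$ alone.

*The case $n=0$ and $\rho=0$ cannot occur.* By (C1), the chain would have a single member $A_1$, which is the support of $D$ and so is not deleted. By (C4), $x_1=[0,r_1)$ is a word of $D$ beginning with $y$, and $h\ge q$.

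Align the text of $D$ so that its own tour passes through $y=[0,h)$. The text then agrees with $x_1$. One turn of that tour stays inside $[0,h+q)$, so this interval contains an input string of $D$. But $x_1$ is a factor of a different input string. Hence $r_1<h+q$.

The ordered list $y,\ x_1,\ [q,q+h)$ now gives $c(\{D\},x_1)\le q$. By (9), $c_0(\{D\},x_1)\le r_1<q+p_{A_1}$. Thus $\pi(\{D\},x_1)\le q$, contradicting (1). ∎

**Proof of Theorem 2.** For (a), apply Lemma 4 with $R$ the set of all cycles, and let $s(A)$ be the support of $A$. This does not depend on the state.

After Phase 1, form a plan as follows.

- Each easy cycle uses the link in the definition of easy, with excess zero.
- Each other loose cycle with deleted support links to the root, with excess at most $(\ell_A-p_A)^+$.
- The remaining loose cycles are partitioned by Lemma 6, with total excess at most $2E$.

Every link decreases $m$ or ends at the root or at a two-element unit. So the links are acyclic. Lemma 3 and the cost bound for Phase 1 give (a).

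For (b), apply Lemma 4 instead to the set $R$ of cycles that are loose and not easy after Phase 1. No support is deleted, so every block is full. The same construction has total excess at most $\frac53E$. ∎

## 6. Going below two

### A linear program

Fix $K=10^4$. A *piece* is a triple $P=(\sigma_P,X_P,Y_P)$ such that:

- $\sigma_P$ is a word covered by at most $2K^2+K$ occurrences of oriented input strings;
- $Y_P\subseteq X_P$ are sets of cycles, and $|X_P|\le K$;
- up to orientation, $\sigma_P$ contains at least one string of each cycle in $X_P$, and all strings of each cycle in $Y_P$.

There are polynomially many pieces. They can be listed by enumerating the covering strings, their offsets and the two sets.

The occurrences of input strings in $\sigma_P$ form an ordered list. So $P$ has a tour of cost $|\sigma_P|$ that visits $\epsilon$ and all those strings.

Let $\mathrm{LP}$ be the minimum of $\sum_P|\sigma_P|\,\xi_P$ over $\xi\ge0$, subject to
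$$\sum_{P:\,A\in X_P}\xi_P+\sum_{P:\,A\in Y_P}\xi_P=2\qquad\text{for every cycle }A. \tag{11}$$
In an integral solution, each cycle is either contained in one piece or touched by two.

**Lemma 7.** $\mathrm{LP}\le(1+1/K)(1+4/K)\,\mathrm{OPT}\le1.0006\,\mathrm{OPT}$.

*Proof.* Use the occurrences in $T$ fixed in Section 4. For each cycle, call the first and last occurrences of its strings its *keys*. If these coincide, or no key of another cycle lies between them, regard them as one *item*. Otherwise regard them as two items. Adjacent items then belong to different cycles.

Give the gap between adjacent items of $A$ and $D$ the weight $p_A+p_D$. The total weight is at most $4W$. Cut every $K$-th gap, choosing the offset so that the cut weight is at most $4W/K$.

Each resulting group has at most $K$ items. Associate with it the factor of $T$ from the start of its first key to the end of its last key. By (F2), consecutive factors overlap by less than the weight of their gap. So their total length is at most $\mathrm{OPT}+4W/K\le(1+4/K)\,\mathrm{OPT}$.

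Consider a group whose factor has length $N$. Let $X$ be the set of cycles with an item in the group. Call a cycle *internal* if all its items are in the group. All its strings then occur in the factor. Let $Y$ consist of the internal cycles whose strings all have length at least $N/K^2$.

Among the fixed occurrences of the strings of $Y$, choose an inclusion-minimal subfamily with the same union. It covers each position at most twice, so it has at most $2K^2$ members. Add one key in the group for each cycle in $X$, and delete all positions of the factor not covered by the chosen occurrences. The resulting word $\sigma$ has length at most $N$, and $(\sigma,X,Y)$ is a piece.

For each internal $A\notin Y$, also take the piece $(w,\{A\},\emptyset)$, where $w$ is a string of $A$ shorter than $N/K^2$. These extra pieces have total length at most $N/K$.

Give each piece taken weight one, counting repetitions. Every cycle now belongs either to one $X_P$ and the corresponding $Y_P$, or to two sets $X_P$ and no $Y_P$. Thus (11) holds. ∎

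### Rounding

Compute an optimal solution $\xi$, and put $\theta_A=\sum_{P:\,A\in Y_P}\xi_P$. Since $Y_P\subseteq X_P$, constraint (11) gives $0\le\theta_A\le1$.

For a parameter $v\in(0,1)$, choose each piece independently with probability $1-v^{\xi_P}\le\xi_P\ln(1/v)$. The expected total length of the chosen pieces is at most $\ln(1/v)\,\mathrm{LP}$. A cycle $A$ lies in no chosen $X_P$ with probability $v^{2-\theta_A}$, and in no chosen $Y_P$ with probability $v^{\theta_A}$.

We perform two runs and return the shorter result.

- **Run I** uses $v=15/16$. Cycles in a chosen $X_P$ are grounded. All others are loose.
- **Run II** uses $v=3/5$. Cycles in a chosen $Y_P$ are deleted. Other cycles in a chosen $X_P$ are grounded. The rest are loose.

In each run, take the tours of the chosen pieces, the own tours of the non-deleted cycles, and the completion from Theorem 2. Every grounded cycle is adjacent to the tour of a piece, and every string of a deleted cycle is visited by such a tour. So the family is connected and visits $\epsilon$ and all input strings. It therefore yields a solution.

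Let $Z_1,Z_2$ be the lengths obtained in the two runs. Theorem 2(b) gives
$$\mathbb E Z_1\le\ln\tfrac{16}{15}\cdot\mathrm{LP}+\sum_Ap_A\Bigl(1+(\tfrac{15}{16})^{2-\theta_A}\Bigr)+\tfrac53E. \tag{12}$$

For Run II, recall that the map $s$ does not depend on the sample. Conditioning on $A$ being loose only excludes the pieces with $A\in X_P$. Hence, when $s(A)$ is not the root,
$$\Pr[A\text{ loose and }s(A)\text{ deleted}]\le v^{2-\theta_A}\bigl(1-v^{\theta_{s(A)}}\bigr)\le v(1-v)=\tfrac6{25}.$$
When $s(A)$ is the root, the probability is zero. Theorem 2(a) and (F3) now give
$$\mathbb E Z_2\le\ln\tfrac53\cdot\mathrm{LP}+\sum_Ap_A\Bigl((\tfrac35)^{\theta_A}+(\tfrac35)^{2-\theta_A}\Bigr)+2E+\tfrac6{25}\mathrm{OPT}. \tag{13}$$

Take $\frac34$ of (12) and $\frac14$ of (13). The coefficient of $\mathrm{LP}$ is less than $0.17612$, that of $E$ is $1.75$, and that of $\mathrm{OPT}$ is $0.06$. The coefficient of $p_A$ is $f(\theta_A)$, where
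$$f(\theta)=\tfrac34\Bigl(1+(\tfrac{15}{16})^{2-\theta}\Bigr)+\tfrac14\Bigl((\tfrac35)^\theta+(\tfrac35)^{2-\theta}\Bigr).$$
This function is convex, with $f(0)<1.75$ and $f(1)=1.753125$. Using Lemma 7 and $W+E=\mathrm{OPT}$, we obtain
$$\tfrac34\mathbb E Z_1+\tfrac14\mathbb E Z_2\le(0.17612\cdot1.0006+1.753125+0.06)\,\mathrm{OPT}<1.9894\,\mathrm{OPT}. \tag{14}$$

### Derandomization

We use limited independence. In each run, the upper bound on the output length supplied by Theorem 2 is a constant plus a linear combination of two kinds of indicators:

1. a given piece $P$ is chosen, with coefficient $|\sigma_P|$;
2. no piece of a given family $\mathcal F$ is chosen, where $\sum_{P\in\mathcal F}\xi_P\le3$.

In particular, the indicator that $A$ is loose and $s(A)$ is deleted is a difference of two indicators of the second kind. By (F3), the absolute values of the coefficients of the second kind total at most $2W+2\,\mathrm{OPT}\le4\,\mathrm{OPT}$.

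Choose a prime $Q$ of polynomial size that is at least $2\cdot10^5$ times the number of pieces. Round each sampling probability down to a multiple of $1/Q$, with error at most $2/Q$. This does not increase the expectations of the first kind. Under independent sampling, it changes each expectation of the second kind by at most $10^{-5}$.

Now generate the choices by thresholding the values of a random polynomial of degree less than $12$ over $\mathbb F_Q$ at distinct points. The choices are then 12-wise independent. The sampling probabilities in any family $\mathcal F$ above sum to at most $3\ln\frac53<2$. By the Bonferroni inequalities, the probability that none of its pieces is chosen differs from its value under full independence by at most $2^{12}/12!<10^{-5}$.

Thus the bound in (14) increases by at most $8\cdot10^{-5}\,\mathrm{OPT}$ and remains below $1.99\,\mathrm{OPT}$. Try all $Q^{12}$ polynomials in both runs, and return the shortest solution. This takes polynomial time and proves Theorem 1. ∎
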